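\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The error term for Ramsey numbers of books}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The book $B_n^{(k)}$ consists of $n$ copies of $K_{k+1}$ sharing a common $K_k$. Thomason conjectured in 1982 that its Ramsey number is at most $2^k(n+k-2)+2$. We disprove this by showing that $r(B_n^{(3)})\ge 8n+\sqrt n$ for a set of integers $n$ of positive lower density. We also prove that
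\[
r(B_n^{(k)})=2^kn+O_k(\sqrt n)
\]
for every $k\ge 3$. For $k=3$ this error term is therefore best possible.
\end{abstract}

\maketitle

\section{Introduction and results}

The \emph{book} $B_n^{(k)}$ is the graph obtained by joining $n$ new vertices to all vertices of a complete graph $K_k$. Its \emph{Ramsey number} $r(B_n^{(k)})$ is the least $N$ such that every colouring of the edges of $K_N$ with two colours contains a monochromatic copy of $B_n^{(k)}$. These numbers were first studied by Erd\H os, Faudree, Rousseau, and Schelp~\cite{EFRS} and by Thomason~\cite{Tho1982}. They matter because upper bounds for the Ramsey numbers of complete graphs are usually proved by first finding a large monochromatic book (see~\cite{Con2019} and~\cite{CFW}).

We shall work with the normalisation
\[
\nu_k(n)=\frac{r(B_n^{(k)})-2^kn}{\sqrt n}.
\]
A random colouring gives $r(B_n^{(k)})\ge 2^kn-o(n)$ for fixed $k$. Thomason~\cite{Tho1982} conjectured that
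\begin{equation}
r(B_n^{(k)})\le 2^k(n+k-2)+2\quad\text{for all $k$ and $n$},   \label{eqn:conj}
\end{equation}
which would force $\limsup_{n\to\infty}\nu_k(n)\le 0$. The bound~\eqref{eqn:conj} is easy for $k=1$. For $k=2$ it is a theorem of Rousseau and Sheehan~\cite{RS}, who also showed that equality holds infinitely often.

For $k\ge 3$, even the leading term was unknown until Conlon~\cite{Con2019} proved that $r(B_n^{(k)})=2^kn+o(n)$. Conlon, Fox, and Wigderson~\cite{CFW} sharpened this to
\begin{equation}
r(B_n^{(k)})=2^kn+O_k\bigg(\frac{n}{(\log\log\log n)^{1/25}}\bigg).   \label{eqn:CFW}
\end{equation}
To our knowledge,~\eqref{eqn:CFW} is the best upper bound so far and~\eqref{eqn:conj} has remained undecided for every $k\ge 3$. Our first result shows that the conjecture is false.

\begin{theorem}
\label{thm:counter}
We have $\limsup_{n\to\infty}\nu_3(n)\ge 2$. More precisely, for each $\e>0$ there exists $\alpha>0$ such that $\nu_3(n)\ge 2-\e$ whenever $(1-\alpha)4^m\le n\le 4^m$ for a sufficiently large integer $m$.
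\end{theorem}

Thus~\eqref{eqn:conj} fails for a set of integers $n$ of positive lower density. For a concrete case, we shall see that $r(B_{257}^{(3)})\ge 2081$, whereas the conjectured bound is $2066$. Our second result replaces the error term in~\eqref{eqn:CFW} by $O_k(\sqrt n)$, which is optimal for $k=3$ by Theorem~\ref{thm:counter}.

\begin{theorem}
\label{thm:error}
For each $k\ge 3$, the sequence $\nu_k(n)$ is bounded.
\end{theorem}

The use of Spencer's theorem in our lower bounds, and the proof of Theorem~\ref{thm:three} below, adapt the method by which Schmidt~\cite{Sch2019} proved the Patterson--Wiedemann conjecture. He takes a function that is constant on the cosets of a multiplicative subgroup of a finite field, chooses the field so that the relevant Gauss sums are nearly real with a prescribed sign, and treats a small remaining part of the field with Spencer's discrepancy theorem. For books, the sign of the Gauss sum decides whether a term of order $\sqrt n$ is gained or lost, and Spencer's theorem lets us change the number of vertices without losing that term.

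In Theorem~\ref{thm:counter} the Gauss sum is quadratic and exactly real. With three colours it is cubic, and we control its argument by equidistribution, as in~\cite{Sch2019}. This gives a gain for all large $n$, already when $k=2$. Write $r(B_n^{(2)};3)$ for the Ramsey number with three colours.

\begin{theorem}
\label{thm:three}
We have $r(B_n^{(2)};3)\ge 9n+(6-o(1))\sqrt n$ as $n\to\infty$.
\end{theorem}

We do not determine $\limsup\nu_3(n)$, and we do not decide whether~\eqref{eqn:conj} holds for any particular $k\ge 4$.

\section{Proofs of the lower bounds}
\label{sec:lower}

An \emph{extension} of a monochromatic $K_k$ is a further vertex that is joined to all of its vertices in the colour of the $K_k$. Hence $r(B_n^{(k)})>N$ if and only if $K_N$ has a colouring in which every monochromatic $K_k$ has fewer than $n$ extensions. We write $A\ll B$ for $A=O(B)$.

Let $q\ge 4$ be a power of $2$ and let $\psi$ be the canonical additive character of $\FF_q$. For $x,y\in\FF_{q^2}$, put
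\[
f(x)=\psi(x^{q+1})\quad\text{and}\quad W(x,y)=\psi(xy^q+x^qy).
\]
Both functions take values in $\{-1,1\}$, and $f$ is constant on the cosets of the subgroup of order $q+1$ of $\FF_{q^2}^*$. The functions $W(\cdot,a)$ for $a\in\FF_{q^2}$ are the distinct additive characters of $\FF_{q^2}$, and
\begin{equation}
f(x+y)=f(x)f(y)W(x,y).   \label{eqn:polar}
\end{equation}
Let $X=\{x\in\FF_{q^2}:f(x)=-1\}$ and give each edge $xy$ of the complete graph on $X$ the colour $W(x,y)$.

\begin{proposition}
\label{pro:quadric}
We have $\abs{X}=(q^2+q)/2$. If $uvw$ is a triangle in $X$ of colour $\sigma\in\{-1,1\}$, then at most $q^2/16$ elements $x\in X$ satisfy
\begin{equation}
W(x,u)=W(x,v)=W(x,w)=\sigma.   \label{eqn:ext}
\end{equation}
\end{proposition}
\begin{proof}
The map $x\mapsto x^{q+1}$ takes each value in $\FF_q^*$ exactly $q+1$ times, so the Gauss sum $\sum_xf(x)$ equals $1-(q+1)=-q$. By~\eqref{eqn:polar} we then have $\sum_xf(x)W(x,a)=-qf(a)$. Since $(1-f)/2$ is the indicator function of $X$, we obtain
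\[
S(a):=\sum_{x\in X}W(x,a)=\begin{cases}
(q^2+q)/2 & \text{for $a=0$}\\
qf(a)/2 & \text{for $a\ne 0$}.
\end{cases}
\]
This gives $\abs{X}$. The number $T$ of solutions of~\eqref{eqn:ext} in $X$ satisfies
\begin{multline}
8T=S(0)+\sigma\big(S(u)+S(v)+S(w)\big)\\
+S(u+v)+S(u+w)+S(v+w)+\sigma S(u+v+w).   \label{eqn:eight}
\end{multline}
From~\eqref{eqn:polar} we find that $f(u+v)=\sigma$ and $f(u+v+w)=-\sigma$. Hence $\sigma S(u)=-\sigma q/2$ and $S(u+v)=\sigma q/2$, and by symmetry the six middle terms in~\eqref{eqn:eight} cancel. If $u+v+w\ne 0$, then the last term is $-q/2$, and so $T=q^2/16$. If $u+v+w=0$, then $\sigma=-f(0)=-1$, and so $T=0$.
\end{proof}

For $q=64$ this gives $r(B_{257}^{(3)})>2080$.

\begin{remark}
The edges of colour $1$ form a classical strongly regular graph, denoted by $NO^-_{2m}(2)$ for $q=2^m$ in~\cite{BVM}. Thomason~\cite{Tho1989} used graphs derived from binary quadratic forms to disprove a conjecture of Erd\H os on the total number of monochromatic copies of $K_4$. What we need here is that every single monochromatic triangle has few extensions. The colouring does not help for $k\ge 4$, because the vertices of a $K_4$ of colour $1$ can sum to zero.
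\end{remark}

To reach other values of $n$, we delete vertices evenly. This rests on the following theorem of Spencer.

\begin{lemma}[{\cite[Theorem~7]{Spe1985}}]
\label{lem:spencer}
For every $M\times L$ matrix $A$ with $M\ge L$ and entries in $[-1,1]$, there is a vector $z\in\{-1,1\}^L$ such that all entries of $Az$ are $O(\sqrt{L\log(2M/L)})$. The implied constant is absolute.
\end{lemma}

The standard device of repeated halving turns this into a statement about subsets of prescribed density.

\begin{lemma}
\label{lem:delete}
Let $V$ be a set of size $N$, let $M\ge N$, and let $\mathcal F$ be a family of at most $M$ functions $V\to[-1,1]$. For each $\theta\in(0,1)$, there is a subset $V'$ of $V$ such that, for all $\phi\in\mathcal F$,
\[
\sum_{x\in V'}\phi(x)=(1-\theta)\sum_{x\in V}\phi(x)+O\bigg(\sqrt{\theta N\log\frac{eM}{\theta N}}\bigg).
\]
The implied constant is absolute.
\end{lemma}
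\begin{proof}
The function $\Delta(L)=\sqrt{L\log(eM/L)}$ is increasing on $(0,M]$ and satisfies $\Delta(2L)\le\sqrt2\,\Delta(L)$ there. Given a nonempty subset $Z$ of $V$, arrange all but at most one of its elements in pairs $\{y,y'\}$ and apply Lemma~\ref{lem:spencer} to the numbers $(\phi(y)-\phi(y'))/2$. Choosing one element of each pair according to the resulting signs gives a subset $Z'$ with $\abs{Z'}\le\abs{Z}/2$ and
\[
\sum_{Z'}\phi=\frac12\sum_Z\phi+O(\Delta(\abs{Z}))\quad\text{for all $\phi\in\mathcal F$}.
\]
Iterating, we get sets $V=V_0\supseteq V_1\supseteq\cdots$, eventually empty, with $\abs{V_j}\le 2^{-j}N$ and
\[
\Big\lvert\sum_{V_j}\phi-2^{-j}\sum_V\phi\Big\rvert\ll\sum_{i=1}^j2^{i-j}\Delta(2^{1-i}N)\ll\Delta(2^{-j}N).
\]
The same estimate follows for $V_{j-1}\setminus V_j$ in place of $V_j$. Write $\theta=\sum_{j\in J}2^{-j}$ and obtain $V'$ by removing $V_{j-1}\setminus V_j$ from $V$ for all $j\in J$. The total error is $\ll\sum_{i\ge0}\Delta(2^{-i}\theta N)\ll\Delta(\theta N)$.
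\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
We may assume that $\e<1$. Put $\eta=\e/100$ and $q=2^{m+2}$, let $0<\alpha\le\eta$, and suppose that $(1-\alpha)4^m\le n\le 4^m$. Define $\theta$ by
\[
(1-\theta)q^2/16=n-2\eta q,
\]
so that $0<\theta\le 2\alpha$ for large $m$. Apply Lemma~\ref{lem:delete} to $X$ and the $q^2$ characters $W(\cdot,a)$. The error term is $O(q\sqrt{\theta\log(2e/\theta)})$. Hence, if $\alpha$ is small enough in terms of $\eta$, we obtain $X'\subseteq X$ with
\[
\Big\lvert\sum_{x\in X'}W(x,a)-(1-\theta)S(a)\Big\rvert\le\eta q\quad\text{for all $a\in\FF_{q^2}$}.
\]
By Proposition~\ref{pro:quadric} and the analogue of~\eqref{eqn:eight} for $X'$, a monochromatic triangle in $X'$ has at most $(1-\theta)q^2/16+\eta q<n$ extensions in $X'$. Taking $a=0$, we conclude that
\[
r(B_n^{(3)})>\abs{X'}\ge(1-\theta)\frac{q^2+q}{2}-\eta q\ge 8n+\big(\tfrac12-18\eta\big)q.
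\]
Since $q\ge4\sqrt n$, the theorem follows.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:error}]
Let $n$ be large. By the prime number theorem for arithmetic progressions, with its classical error term, there is a prime $p\equiv1\pmod 4$ with $2^kn\le p\le 2^kn(1+1/\log n)$. Colour the edge $xy$ on $\FF_p$ by the quadratic character of $x-y$. It is well known, and immediate from Weil's bound~\cite[Theorem~5.41]{LN}, that each monochromatic $K_k$ then has at most $2^{-k}p+k\sqrt p$ extensions.

For a constant $C>0$, define $\theta$ by $(1-\theta)p=2^kn-C\sqrt n$. Then $1\le\theta p\le 2^{k+1}n/\log n$ for large $n$. Apply Lemma~\ref{lem:delete}, with $M=p^k$, to the constant function $1$ and the indicator functions of the sets of extensions. The error term is $O_k(\sqrt n)$, independently of $C$. We get a colouring on $2^kn-C\sqrt n+O_k(\sqrt n)$ vertices in which every monochromatic $K_k$ has at most $n-2^{-k}C\sqrt n+O_k(\sqrt n)$ extensions. This is less than $n$ if $C$ is large in terms of $k$.
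\end{proof}

For Theorem~\ref{thm:three} we need Hecke's equidistribution theorem with an error term. Write $\omega=e^{2\pi i/3}$.

\begin{lemma}[{see~\cite{Mit1956}}]
\label{lem:hecke}
For each arc $I$ of the unit circle of positive length, there are $c_1,c_2>0$ such that the number of primes $\varpi$ of $\ZZ[\omega]$ with $\varpi\equiv-1\pmod 3$, $\varpi/\abs{\varpi}\in I$, and $\abs{\varpi}^2\le x$ equals $c_1\Li(x)+O(xe^{-c_2\sqrt{\log x}})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $p\equiv 1\pmod 3$ be prime and let $\chi$ be a cubic character of $\FF_p$. Since $\chi(-1)=1$, we may colour the edge $xy$ by $\chi(x-y)$. After an affine substitution, the number of extensions of any edge becomes
\[
\frac19\sum_{i,j=0}^2\;\sum_{x\ne0,1}\chi^i(x)\chi^j(1-x)=\frac{p-8+2\re J}{9},
\]
where $J=\sum_x\chi(x)\chi(1-x)$. In terms of the Gauss sum $G(\chi)$ we have $J=G(\chi)^3/p$. Moreover $J$ is a prime of $\ZZ[\omega]$ of norm $p$ with $J\equiv-1\pmod 3$~\cite[Section~8.3]{IR}, and this determines $J$ up to complex conjugation.

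Let $0<\e<1$ and put $L=9n+(6-4\e)\sqrt n$. Apply Lemma~\ref{lem:hecke} to a short arc around $-1$. The primes counted there have prime norm, because the inert primes congruent to $-1$ modulo $3$ are positive integers. For large $n$ we can therefore choose $p$ such that
\[
1\le p-L\ll n/(\log n)^2\quad\text{and}\quad 2\re J\le-(2-\e)\sqrt p.
\]
Define $\theta$ by $(1-\theta)p=L$ and apply Lemma~\ref{lem:delete} as in the previous proof, with $M=p^2$. The error term is now $o(\sqrt n)$. There remain $L+o(\sqrt n)$ vertices, and every edge has at most
\[
\frac{L-(6-3\e)\sqrt n}{9}+o(\sqrt n)<n
\]
extensions among them.
\end{proof}

\section{Proof of the upper bound}
\label{sec:upper}

The upper bound in Theorem~\ref{thm:error} is an immediate consequence of the following result.

\begin{proposition}
\label{pro:upper}
For each $k\ge3$ there is a constant $C$ such that, for all sufficiently large $N$, every colouring of $K_N$ with two colours contains a monochromatic $K_k$ with at least $2^{-k}N-C\sqrt N$ extensions.
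\end{proposition}

We start from the stability theorem of Conlon, Fox, and Wigderson. A colouring of $K_N$ with two colours is \emph{$\theta$-quasirandom} if, for all disjoint vertex sets $Y$ and $Z$, the number of edges of either colour between them differs from $\abs{Y}\abs{Z}/2$ by at most $\theta N^2$.

\begin{lemma}[\cite{CFW}]
\label{lem:CFW}
For each $k\ge2$ and $\theta\in(0,1/2)$ there exists $\beta>0$ such that, for sufficiently large $N$, every colouring of $K_N$ that is not $\theta$-quasirandom contains a monochromatic $K_k$ with at least $(2^{-k}+\beta)N$ extensions.
\end{lemma}

Fix $k\ge3$ and suppose that Proposition~\ref{pro:upper} fails. Then there is a sequence of colourings, with $N\to\infty$, in which every monochromatic $K_k$ has at most $2^{-k}(1-g)N$ extensions, where $0<g\le1$ and
\begin{equation}
g\sqrt N\to\infty.   \label{eqn:g}
\end{equation}
For the rest of the paper we work along this sequence, with $N$ large. Implied constants may depend on $k$.

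Let $V$ be the vertex set, let $W(u,v)\in\{-1,1\}$ be the colour of the edge $uv$, and put $W(u,u)=1$. Expectations, inner products, and the norms $\norm{\cdot}_s$ refer to the uniform probability measures on $V$ and its powers. Products and powers of functions are pointwise, $\bar h$ is the mean of $h$, and $h_+$ and $h_-$ are its positive and negative parts. For functions $A,B$ on $V^2$ and $h$ on $V$, put
\[
(A*B)(u,v)=\EE_xA(u,x)B(x,v),\qquad (A*h)(u)=\EE_xA(u,x)h(x).
\]
Write $W_j=W*\dots*W$, with $j$ factors. Let $\delta\le 1$ be the norm of the operator $h\mapsto W*h$ on $L^2(V)$, so that also $\norm{W*B}_2\le\delta\norm{B}_2$. Lemma~\ref{lem:CFW} and the eigenvalue characterisation of quasirandomness~\cite{CGW} give $\delta=o(1)$. Since $\norm{W}_2=1$, we have $\delta\ge N^{-1/2}$.

We measure degrees, codegrees, and triangles by
\[
d=W*1,\qquad c=W_2,\qquad \tau(u)=W_3(u,u)=\EE_v\,c(u,v)W(u,v),
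\]
and we put $\gamma=\norm{c}_4$ and $\mu=\EE\,c^3$. Since $c(u,u)=1$, $\delta^2\le\norm{c}_2$, and $\norm{c(u,\cdot)}_2\le\delta$, we have
\begin{equation}
\gamma^4\ge 1/N,\qquad\delta^2\le\gamma,\qquad\norm{\tau}_\infty\le\delta,\qquad\norm{\tau}_4\le\gamma.   \label{eqn:basic}
\end{equation}
The functions $T_j(u_1,\dots,u_j)=\EE_xW(u_1,x)\cdots W(u_j,x)$ satisfy $\norm{T_j}_2^2=\EE\,c^j$. In particular $\mu\ge0$, and
\begin{equation}
\norm{T_3}_2=\sqrt\mu,\qquad \norm{T_j}_2\le\norm{T_4}_2=\gamma^2\quad\text{for $j\ge4$}.   \label{eqn:T}
\end{equation}
We shall show that $g\ll\gamma^2$ and that $c(u,v)$ is close to $-W(u,v)(a(u)+a(v))$ for some function $a$. The fourth moment of a function of this shape will turn out to be too small.

To express our assumption, let $\ell\in\{0,1,2\}$ and call the vertices $1,\dots,\ell$ of $\{0,1,\dots,k\}$ \emph{roots} and the others \emph{free}. Let $\mathcal H_\ell$ be the set of graphs on $\{0,1,\dots,k\}$ in which $0$ is not isolated and no edge joins two roots. For $H\in\mathcal H_\ell$ with $e(H)$ edges and for $\sigma\in\{-1,1\}$, define the functions
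\[
t_H(u_1,\dots,u_\ell)=\EE\prod_{ij\in E(H)}W(u_i,u_j),\qquad \Phi_{\ell,\sigma}=\sum_{H\in\mathcal H_\ell}\sigma^{e(H)}t_H,
\]
where the expectation is over the variables $u_i$ with $i$ free. Then
\[
\Phi_{\ell,\sigma}=\EE\Bigg[\prod_{\substack{1\le i<j\le k\\ j>\ell}}\big(1+\sigma W(u_i,u_j)\big)\cdot\bigg(\EE_{u_0}\prod_{i=1}^k\big(1+\sigma W(u_0,u_i)\big)-1\bigg)\Bigg].
\]
If $u_1,\dots,u_k$ are distinct and form a $K_k$ of colour $\sigma$, then the last factor is at most $-g+k2^k/N\le-g/2$. For distinct roots, the tuples with a repeated entry contribute $O(1/N)$. For $\ell=0$ the first product has mean $1+o(1)$, by quasirandomness. Hence
\begin{align}
\Phi_{0,\sigma}&\le-g/3&&\text{for both $\sigma$},   \label{eqn:Phi0}\\
\Phi_{1,\sigma}(u)&\le O(1/N)&&\text{for both $\sigma$ and all $u$},   \label{eqn:Phi1}\\
\Phi_{2,\sigma}(u,v)&\le O(1/N)&&\text{for $u\ne v$ and $\sigma=W(u,v)$}.   \label{eqn:Phi2}
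\end{align}
We first extract pointwise bounds.

\begin{lemma}
\label{lem:pointwise}
We have $\norm{d}_\infty\ll\delta$, and $c(u,v)\le O(\delta)$ for all $u\ne v$.
\end{lemma}
\begin{proof}
Let $\ell\in\{1,2\}$. If $H$ has an edge between two free vertices, then fixing all other variables shows that $\abs{t_H}\le\delta$. The remaining graphs contribute exactly $y^{k-\ell}(y-1)$ to $\Phi_{\ell,\sigma}$, where
\[
y=\EE_x\prod_{i=1}^\ell\big(1+\sigma W(u_i,x)\big).
\]
Thus $y\le1+O(\delta)$ in the situations of~\eqref{eqn:Phi1} and~\eqref{eqn:Phi2}. In the first we have $y=1+\sigma d(u)$, and in the second $y=1+\sigma d(u)+\sigma d(v)+c(u,v)$.
\end{proof}

Next we linearise~\eqref{eqn:Phi0}--\eqref{eqn:Phi2}. All errors will be measured by
\[
\lambda=\gamma^2+\sqrt\mu+\norm{W_3}_2+\norm{W*d}_2+\norm{d}_4^2.
\]
Define
\[
a=\tfrac12\bar\tau-\tau,\qquad b(u,v)=W(u,v)\big(a(u)+a(v)\big),\qquad F=c+b.
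\]
By~\eqref{eqn:basic}, the functions $a$ and $b$ are $O(\delta)$ pointwise, and the $L^4$ norms of $a$, $b$, and $F$ are $O(\gamma)$.

\begin{lemma}
\label{lem:linear}
We have
\[
g\ll\lambda,\qquad\norm{d-(k-1)a}_2\ll\lambda,\qquad\norm{F_+}_2\ll\lambda.
\]
\end{lemma}
\begin{proof}
Let $H\in\mathcal H_\ell$. If some free vertex has degree $j\ge3$, then we average over this vertex first and obtain $\norm{t_H}_2\le\norm{T_j}_2\le\lambda$ from~\eqref{eqn:T}.

Now suppose that all free vertices have degree at most $2$. Discard the isolated vertices of $H$ and consider the components of the graph induced on the remaining free vertices. Each component, together with its edges to the roots, is a path or a cycle, and $t_H$ has one factor for each component. With $u$ and $v$ denoting root variables, the possible factors are
\begin{gather*}
W_j(u,v)\quad(j\ge2),\qquad W_j(u,u)\quad(j\ge3),\qquad (W_j*1)(u)\quad(j\ge1),\\
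\EE_xW_j(x,x)\quad(j\ge3),\qquad \EE_x(W_j*1)(x)\quad(j\ge1).
\end{gather*}
All of them are bounded by $1$ in absolute value. The first members of these five families are $c$, $\tau$, $d$, $\bar\tau$, and $\bar d$. We call them \emph{basic}. Their $L^4$ norms are at most $\sqrt\lambda$. Every other factor has $L^2$ norm at most $\lambda$, because
\begin{align*}
\norm{W_j}_2&\le\norm{W_3}_2&&\text{for $j\ge3$},\\
\abs{W_j(u,u)}&\le\EE_v\,c(u,v)^2&&\text{for $j\ge4$},\\
\norm{W_j*1}_2&\le\norm{W*d}_2&&\text{for $j\ge2$}.
\end{align*}
It follows that $\norm{t_H}_2\le\lambda$, unless $t_H$ consists of a single basic factor. In that case the component contains the vertex $0$. Counting these graphs, we find that, up to functions of $L^2$ norm $O(\lambda)$,
\begin{align*}
\Phi_{0,\sigma}&=\sigma\Big(k\bar d+\tbinom k2\bar\tau\Big),\\
\Phi_{1,\sigma}(u)&=\sigma\Big(d(u)+(k-1)\big(\tau(u)+\bar d\,\big)+\tbinom{k-1}2\bar\tau\Big),\\
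\Phi_{2,\sigma}(u,v)&=c(u,v)+\sigma\Big(d(u)+d(v)+(k-2)\big(\tau(u)+\tau(v)+\bar d\,\big)+\tbinom{k-2}2\bar\tau\Big).
\end{align*}
Note that $N^{-1/2}\le\gamma^2\le\lambda$. Using~\eqref{eqn:Phi0} for both signs, we get $g\ll\lambda$ and $\bar d=-(k-1)\bar\tau/2+O(\lambda)$. The bracket in the second line therefore equals $d(u)-(k-1)a(u)+O(\lambda)$, and so~\eqref{eqn:Phi1} for both signs gives the second assertion. Substituting these two relations, we see that the bracket in the third line equals $a(u)+a(v)$, up to a function of $L^2$ norm $O(\lambda)$. The last assertion now follows from~\eqref{eqn:Phi2}, since the diagonal contributes only $O(N^{-1/2})$ to $\norm{F_+}_2$.
\end{proof}

The one-sided bound on $F$ is enough to control every term of $\lambda$.

\begin{lemma}
\label{lem:bootstrap}
We have $\lambda\ll\gamma^2$ and $\EE\abs{F}^3\ll\gamma^4$.
\end{lemma}
\begin{proof}
We use $\gamma\le\sqrt\lambda$ throughout. Write $d=(k-1)a+d'$. By Lemmas~\ref{lem:pointwise} and~\ref{lem:linear} we have $\norm{d'}_\infty\ll\delta$ and $\norm{d'}_2\ll\lambda$. Hence $\norm{W*a}_2\ll\lambda$ and
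\begin{equation}
\norm{d}_4^2\ll\gamma^2+\delta\lambda.   \label{eqn:b1}
\end{equation}
The function $F*1=W*d+ad+W*a$ has $L^2$ norm $O(\lambda)$. Since $\abs{F}=2F_+-F$, the same holds for $\abs{F}*1$. As $F$ is symmetric, this gives
\begin{equation}
\norm{F}_1\ll\lambda\quad\text{and}\quad\EE\,\abs{F(u,v)}\big(a(u)^2+a(v)^2\big)\ll\lambda\gamma^2.   \label{eqn:weighted}
\end{equation}
Therefore
\[
\norm{W*a}_2^2=\ip{a,c*a}=\ip{a,F*a}-2\ip{a^2,W*a}\ll\lambda\gamma^2,
\]
and so
\begin{equation}
\norm{W*d}_2\ll\gamma\sqrt\lambda+\delta\lambda.   \label{eqn:b2}
\end{equation}

Since $c=F-b$, we have the identity $4c^3=F(2F-3b)^2+3Fb^2-4b^3$. Taking expectations gives
\[
4\mu+\EE\,F_-(2F-3b)^2=\EE\,F_+(2F-3b)^2+3\,\EE\,Fb^2-4\,\EE\,b^3.
\]
Each term on the right is $O(\lambda\gamma^2)$. For the first this follows from Lemma~\ref{lem:linear} and the Cauchy--Schwarz inequality, for the second from~\eqref{eqn:weighted}, and for the third from
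\[
\abs{\EE\,b^3}=\abs{2\ip{a^3,d}+6\ip{a^2,W*a}}\ll\gamma^3\sqrt\lambda+\gamma^2\lambda.
\]
Both terms on the left are nonnegative. Hence
\begin{equation}
\sqrt\mu\ll\gamma\sqrt\lambda   \label{eqn:b3}
\end{equation}
and $\EE\,\abs{F}(2F-3b)^2\ll\lambda\gamma^2$. Because $F^2\ll(2F-3b)^2+b^2$, we conclude from~\eqref{eqn:weighted} that
\begin{equation}
\EE\abs{F}^3\ll\lambda\gamma^2.   \label{eqn:cube}
\end{equation}

It remains to bound $W_3=W*F-W*b$. We have
\[
\norm{F}_2^2\le\big(\norm{F}_1\,\EE\abs{F}^3\big)^{1/2}\ll\lambda\gamma,
\]
and so $\norm{W*F}_2\le\delta\norm{F}_2\ll\gamma\sqrt\lambda$ by~\eqref{eqn:basic}. Moreover
\[
(W*b)(u,v)=c(u,v)a(v)+\EE_xW(u,x)a(x)W(x,v).
\]
The first summand has $L^2$ norm $O(\gamma^2)$, and the squared $L^2$ norm of the second is $\EE\,a(x)a(y)c(x,y)^2\ll\gamma^4$. Thus
\begin{equation}
\norm{W_3}_2\ll\gamma\sqrt\lambda.   \label{eqn:b4}
\end{equation}
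Adding~\eqref{eqn:b1}, \eqref{eqn:b2}, \eqref{eqn:b3}, and~\eqref{eqn:b4} gives $\lambda\ll\gamma\sqrt\lambda+\delta\lambda$. Since $\delta=o(1)$, we obtain $\lambda\ll\gamma^2$, and~\eqref{eqn:cube} gives the second assertion.
\end{proof}

We now complete the proof. The last step is a version of Sidelnikov's fourth moment inequality for unit vectors~\cite{Sid1974}.

\begin{proof}[Proof of Proposition~\ref{pro:upper}]
Lemmas~\ref{lem:linear} and~\ref{lem:bootstrap} give $g\ll\gamma^2$, so that $1/N=o(\gamma^4)$ by~\eqref{eqn:g}. We claim that
\begin{equation}
\norm{F}_4=o(\gamma).   \label{eqn:F4}
\end{equation}
Fix $\theta\in(0,1)$. For $u\in V$, let $Z=\{v\in V:c(u,v)\le-\theta\}$ and put $h=\sum_{v\in Z}W(v,\cdot)$. By Lemma~\ref{lem:pointwise},
\[
\theta^2\abs{Z}^2\le\ip{W(u,\cdot),h}^2\le\norm{h}_2^2\le\abs{Z}+O(\delta)\abs{Z}^2,
\]
and so $\abs{Z}\le2/\theta^2$ for large $N$. Using Lemma~\ref{lem:pointwise} again and $\norm{b}_\infty\ll\delta$, we see that $\abs{F}\le2\theta$ outside a subset of $V^2$ of measure $O(1/(\theta^2N))$. As $F$ is bounded, Lemma~\ref{lem:bootstrap} gives $\EE\,F^4\ll\theta\gamma^4+1/(\theta^2N)$. Since $\theta$ is arbitrary, this proves~\eqref{eqn:F4}.

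We now estimate
\[
R=\EE_u\big(\EE_v\,c(u,v)^2\big)^2=\EE_uW_4(u,u)^2
\]
in two ways. Write $m_j=\EE\,a^j$. Since $b(u,v)^2=(a(u)+a(v))^2$, we have
\begin{align*}
\EE\,b^4&=2m_4+8m_1m_3+6m_2^2,\\
\EE_u\big(\EE_v\,b(u,v)^2\big)^2&=m_4+4m_1m_3+3m_2^2+8m_1^2m_2\ge\tfrac12\,\EE\,b^4.
\end{align*}
From~\eqref{eqn:F4} we have $\norm{c^2-b^2}_2\le\norm{F}_4\norm{c-b}_4=o(\gamma^2)$, and therefore
\begin{equation}
R\ge\big(\tfrac12-o(1)\big)\gamma^4.   \label{eqn:half}
\end{equation}

On the other hand, consider the function
\[
P(u_1,u_2,u_3,u_4)=c(u_1,u_2)c(u_3,u_4)+c(u_1,u_3)c(u_2,u_4)+c(u_1,u_4)c(u_2,u_3).
\]
Expanding gives $\ip{T_4,P}=3R$ and
\[
\norm{P}_2^2=3\norm{c}_2^4+6\norm{W_4}_2^2\le 3R+6\delta^2\lambda^2=3R+o(\gamma^4).
\]
By~\eqref{eqn:T} and the Cauchy--Schwarz inequality, we have $9R^2\le\gamma^4(3R+o(\gamma^4))$. Hence $R\le(\tfrac13+o(1))\gamma^4$, which contradicts~\eqref{eqn:half}.
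\end{proof}

\end{document}
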